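\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Comm}{Comm}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathbf Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PSO}{\mathrm{P\Sigma O}}
\newcommand{\SO}{\mathrm{\Sigma O}}

\title{Commensurations of outer automorphism groups\\ of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group that is a free product of at least eight nontrivial groups; six suffice if $G$ is torsion free. Nothing else is assumed about the factors. We prove that the abstract commensurator of $\Out(G)$ is $\Out(G)$, and that among such groups $G$ is determined by the commensurability class of $\Out(G)$. The theorem also covers relative outer automorphism groups. In particular it gives the commensurator of the McCool group $\PSO_n$ for $n\ge 6$.
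\end{abstract}

\tableofcontents

\section{Introduction}

By Grushko's theorem, a finitely generated group is a free product of finitely many freely indecomposable groups. Automorphisms of free products have been studied since the work of Fouxe-Rabinovitch \cite{FR}, and their geometry resembles that of $\Out(F_n)$: there is an outer space, there are train tracks, and there are hyperbolic graphs \cite{GL1,FM,GH1}. It is natural to ask whether the resemblance extends to rigidity.

For free groups, Khramtsov \cite{Kh} and Bridson--Vogtmann \cite{BV} showed that every automorphism of $\Out(F_n)$ is inner when $n\ge3$. Farb--Handel \cite{FH} proved for $n\ge4$ that every isomorphism between finite index subgroups is a conjugation, as Ivanov \cite{Iv} had done for mapping class groups. Horbez--Wade \cite{HW} gave a second proof, which includes $n=3$ and many subgroups of infinite index. Guerch \cite{Gu2} proved the corresponding theorem for the free product $W_n$ of $n\ge5$ groups of order two. As far as we know, $F_n$ and $W_n$ are the only free products for which this rigidity was known. In this paper we prove it for every finitely generated free product with enough factors.

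\subsection{Statement of results}

Fix a decomposition
$$G=G_1*\cdots*G_k*F_N$$
in which the $G_i$ are nontrivial and finitely generated. They may be infinite cyclic or freely decomposable. Their conjugates are the {\em peripheral subgroups}, and $\F$ denotes the set of these. The {\em rank} of $(G,\F)$ is $k+N$. Our only hypothesis is:
\begin{equation}\tag{$*$}
\text{the rank is at least $8$, or it is at least $6$ and no $G_i$ has order two.}
\end{equation}

Let $\Out(G,\F)$ be the group of outer automorphisms that preserve the set $\F$. Given subgroups $Q_i\le\Out(G_i)$, let $O(G,\F,Q)$ consist of the outer automorphisms that, for each $i$, preserve the conjugacy class of $G_i$ and induce an element of $Q_i$. When every $Q_i$ is trivial we write $\Out^t(G,\F)$. Call a subgroup $\Gamma\le\Out(G,\F)$ {\em full} if, for some $O=O(G,\F,Q)$, the intersection $\Gamma\cap O$ has finite index in both $\Gamma$ and $O$.

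\begin{theorem}\label{main}
Suppose that $(G,\F)$ and $(G',\F')$ satisfy $(*)$. Let $\Phi:\Gamma\to\Gamma'$ be an isomorphism between full subgroups of $\Out(G,\F)$ and $\Out(G',\F')$. Then there is an isomorphism $h:G\to G'$ with $h(\F)=\F'$ such that $\Phi(\gamma)=h\gamma h^{-1}$ for all $\gamma\in\Gamma$. It is unique up to inner automorphisms.
\end{theorem}

\noindent{\bf Commensurators. }The abstract commensurator $\Comm(\Lambda)$ of a group $\Lambda$ is the group of isomorphisms between its finite index subgroups, two being identified if they agree on a finite index subgroup. Applying Theorem~\ref{main} to Grushko decompositions gives the following.

\begin{corollary}\label{cor:comm}
Let $G$ and $G'$ be finitely generated groups, each of which is a free product of at least eight nontrivial groups, or of at least six nontrivial torsion free groups.
\begin{enumerate}
\item The natural map $\Out(G)\to\Comm(\Out(G))$ is an isomorphism.
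\item The automorphism group of a finite index subgroup of $\Out(G)$ is its normalizer. In particular $\Out(\Out(G))=1$.
\item $\Out(G)$ and $\Out(G')$ have isomorphic finite index subgroups if and only if $G\cong G'$.
\end{enumerate}
\end{corollary}

This applies to free products of at least eight nontrivial finite groups, to torsion free hyperbolic groups with at least six free factors, and to right-angled Artin groups whose graphs have at least six components. Part (3) detects finite factors exactly. For example, the free products of eight copies of $\Z/4$ and of eight copies of $\Z/2\times\Z/2$ have non-commensurable outer automorphism groups.

\medskip\noindent{\bf McCool groups. }Fix a basis $x_1,\dots,x_n$ of $F_n$. The group $\PSO_n\le\Out(F_n)$ consists of the classes that send each $x_i$ to a conjugate of itself \cite{Mc}. It is normal in the group $\SO_n$ of classes that send each $x_i$ to a conjugate of some $x_j^{\pm1}$.

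\begin{corollary}\label{cor:mccool}
For $n\ge6$ we have $\Comm(\PSO_n)\cong\SO_n$ and $\Out(\PSO_n)\cong(\Z/2)^n\rtimes S_n$.
\end{corollary}

\noindent{\bf Small rank, and injections. }Some bound on the rank is needed. For a free product of three finite groups $\Out(G)$ is virtually free, and $\Out(W_4)$ has a non-inner automorphism \cite{Gu1}. We do not claim that $(*)$ is optimal, and we do not recover the lowest rank cases of \cite{FH,HW,Gu2}. Unlike the theorem of \cite{FH}, Theorem~\ref{main} does not extend to injections: the inclusion $\langle x_1^2,\dots,x_n^2\rangle<F_n$ induces an injection of $\PSO_n$ into itself that is not onto.

\medskip\noindent{\bf Comparison with free groups. }We follow the plan of Farb--Handel. Twists are recognized through their centralizers, $\Phi$ is normalized until it almost fixes the twists attached to one basis, and the normalization is then carried from basis to basis. The centralizers we use are those of a pair of commuting twist groups, an idea due to Horbez--Wade \cite{HW}. Arbitrary factors cause two new difficulties.
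\begin{enumerate}
\item The earlier proofs compare ranks of abelian subgroups or of direct products of free groups. These ranks may now be infinite. Moreover, any given countable group can occur inside some $\Aut(G_i)$.
\item A finite index subgroup may contain no twist by an element of a given $G_i$. The group $G_i$ must nevertheless be recovered.
\end{enumerate}
The first is dealt with in Proposition~\ref{key} and the second in Lemma~\ref{inner}.

\subsection{Outline of the proof of Theorem~\ref{main}}

\noindent{\bf Terminology. }A {\em verbal subgroup} of a group $R$ will mean the subgroup generated by all values in $R$ of one nontrivial word. We say that $R$ {\em almost fixes} an object if some verbal subgroup fixes it. A {\em normalization} of $\Phi$ is a map $\gamma\mapsto h^{-1}\Phi(\gamma)h$, where $h:G\to G'$ is an isomorphism with $h(\F)=\F'$. It {\em almost fixes} a subgroup $R$ if it is the identity on a verbal subgroup of $R$. At the outset we do not know that any normalization exists.

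\medskip\noindent{\bf Step 1 (Reduction to twists): }A {\em bivalent} splitting has a central vertex group $B$ with either one loop or two peripheral leaves attached. Its twists form a group $K_1\times K_2\cong B\times B$. By an argument of Ivanov, it suffices to find a normalization that almost fixes all such groups (\S\ref{s:end}).

\medskip\noindent{\bf Step 2 (Finding a splitting): }Of two commuting finitely generated groups, one almost fixes a free splitting (\S\ref{s:fix}). This applies to the images of $K_1$ and $K_2$.

\medskip\noindent{\bf Step 3 (Action on bivalent splittings): }The centralizer of $K_2$ maps onto the free product $B$. This limits the ways in which the splitting from Step 2 can be deformed, and we deduce that $\Phi$ matches the stabilizers of bivalent splittings (\S\ref{s:action}).

\medskip\noindent{\bf Step 4 (Recovering a free factor): }Step 3 gives a commensuration from $B$ to a free factor of $G'$. We show that it extends to an isomorphism (\S\ref{s:factor}).

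\medskip\noindent{\bf Step 5 (From one basis to all): }Two such isomorphisms glue to give a normalization, and this normalization works for every basis (\S\ref{s:bases}).

\section{The geometry of free product automorphisms}

\noindent{\bf Notational conventions. }We write $i_g$ for the automorphism $x\mapsto gxg^{-1}$. The preimages in $\Aut(G)$ of $\Out(G,\F)$ and $\Out^t(G,\F)$ are $\Aut(G,\F)$ and $\Aut^t(G,\F)$. We omit $\F$ when it is understood. An element or subgroup is {\em nonperipheral} if it lies in no peripheral subgroup. A {\em basis} is a free product decomposition of $G$ whose members are $k$ peripheral subgroups and $N$ nonperipheral infinite cyclic groups.

\subsection{Splittings and large subgroups}

A {\em splitting} is a minimal action of $G$, without inversions, on a simplicial tree that is not a point, in which edge stabilizers are trivial and peripheral subgroups are elliptic. Splittings are taken up to equivariant homeomorphism, and edges are counted modulo $G$. The {\em vertex groups} are the nontrivial vertex stabilizers $G_v$. They are malnormal free factors, and they inherit peripheral subgroups. A splitting is {\em Grushko} if its vertex groups are the peripheral subgroups. A {\em leaf splitting} is a one-edge splitting $P*P'$ with $P'$ peripheral.

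The number of edges of a splitting is bounded in terms of the rank. Distinct edges give distinct one-edge collapses, and a one-edge splitting is determined by its vertex groups. If $G=P*P'$, there is only one splitting in which $P$ and $P'$ are both elliptic. A subgroup of $G$ whose elements are all elliptic in a splitting is elliptic.

An {\em elementary subgroup} is a peripheral subgroup, or the stabilizer of the axis of a nonperipheral element in a Grushko splitting. Those of the second kind are cyclic or dihedral. A subgroup is {\em large} if it contains two noncommuting nonperipheral elements. We use the following standard consequences of the action on a Grushko splitting.
\begin{itemize}
\item An infinite subgroup that is not large lies in a unique elementary subgroup. Two nontrivial commuting subgroups lie in a common elementary subgroup.
\item A large subgroup contains $F_2$ and has trivial centralizer. Its finite index subgroups and its nontrivial normal subgroups are large.
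\item Consequently, two homomorphisms into $G$ that agree on a subnormal subgroup with large image are equal.
\end{itemize}

\subsection{Verbal subgroups}

Verbal subgroups are characteristic. Every finite index subgroup of $R$ contains one. So does the intersection of two verbal subgroups, and so does a verbal subgroup of a verbal subgroup. We may therefore shrink a verbal subgroup finitely many times in any of these ways. If $R$ contains a nonabelian free group, then every verbal subgroup of $R$ meets that free group nontrivially. In particular a verbal subgroup of a large group is large.

\subsection{Twists}

Let $Y\le\Out(G,\F)$. A splitting $T$ is {\em $Y$-fixed} if $Y$ fixes $T$ and acts trivially on $T/G$. The preimage $E$ of $Y$ in $\Aut(G)$ then acts on $T$, extending the action of $G=\Inn(G)$. The stabilizer $E_e$ of an edge maps isomorphically to $Y$. We call it the {\em lift of $Y$ at $e$}.

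Let $e$ be an oriented edge of a splitting. Collapse all other orbits of edges, let $u$ be the initial vertex of $e$ in the result, and put $P=G_u$. Either $G=P*P'$, where $P'$ fixes the terminal vertex of $e$, or $G=P*\langle x\rangle$, where the terminal vertex is $xu$. For $w\in P$, the {\em twist} $D_e(w)\in\Out^t(G)$ with {\em twistor} $w$ is represented by the automorphism that is the identity on $P$ and that conjugates $P'$ by $w^{-1}$, or sends $x$ to $w^{-1}x$. Its lift at $e$ acts as $i_w$ on $P$ and trivially on the stabilizer of the terminal vertex. The map $D_e$ is a homomorphism, injective if $P$ is large, and
$$\psi D_e(w)\psi^{-1}=D_{\psi e}(\psi(w))\qquad\text{for }\psi\in\Aut(G,\F).$$

\begin{lemma}\label{twists}
Let $e$ be an oriented edge of a one-edge splitting $T$, and let $Y=D_e(W)$ with $W$ large.
\begin{enumerate}
\item If $\hat Y\le\Aut(G)$ maps onto $Y$, then the fixed subgroup of $\hat Y$ is elliptic in $T$.
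\item If also $Y=D_{e'}(W')$, where $e'$ is an oriented edge of a one-edge splitting $T'$ and $W'$ is large, then $T=T'$ and $e'$ is in the orbit of $e$. In particular the centralizer of $Y$ fixes $T$ and acts trivially on $T/G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lift of $Y$ at $e$ fixes no other edge at $u$. Indeed it fixes $pe$ only if $p\in P$ centralizes $W$, and the lift at a translate of $e$ ending at $u$ acts trivially on $P$. So no lift of $Y$ fixes a line pointwise. If $\hat Y$ fixed a hyperbolic element, it would act on the axis by translations, and $[\hat Y,\hat Y]$ would fix the axis pointwise. This is impossible, because $[W,W]$ is large. This proves (1).

Each vertex group of $T$ is fixed pointwise by some group mapping onto $Y$. By (1) it is elliptic in $T'$, and vice versa. Hence $T=T'$. The twist groups for the two orientations of $e$ intersect trivially, which gives (2).
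\end{proof}

\subsection{Fully irreducible automorphisms}

In this subsection the factors need only be countable. The pair $(G,\F)$ is {\em nonsporadic} if its rank is at least three, or if $G=F_2$ and $\F=\emptyset$. A {\em proper free factor} is a nonperipheral vertex group of a splitting. An outer automorphism is {\em fully irreducible} if no nontrivial power preserves the conjugacy class of a proper free factor. We quote the following results.

\begin{theorem}\label{quoted}
Let $(G,\F)$ be nonsporadic.
\begin{enumerate}
\item {\rm\cite{GH1}} $\Out(G,\F)$ acts on a hyperbolic graph whose vertices are the splittings. The loxodromic elements are exactly the fully irreducible ones.
\item {\rm\cite[Theorem 1]{GH1}} A finitely generated subgroup of $\Out(G,\F)$ either contains a fully irreducible element or virtually preserves the conjugacy class of a proper free factor.
\item {\rm\cite{FM,GH1,Ho}} A fully irreducible element rescales some $G$-action on an $\mathbf R$-tree by a factor other than $1$. This tree is arational. In particular its arc stabilizers are trivial, peripheral subgroups are elliptic, and point stabilizers are peripheral or cyclic.
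\item {\rm\cite{FMS1,FMS2}} Let $\phi$ be fully irreducible. The Grushko splittings that carry a metric minimizing the Lipschitz displacement of $\phi$ form a nonempty finite union of $\langle\phi\rangle$-orbits.
\end{enumerate}
\end{theorem}

We also use the standard fact that $\Out^t(G,\F)$ contains a nonabelian free group whose nontrivial elements are fully irreducible. Such groups come from pseudo-Anosov classes of a surface with $k+1$ boundary components, with the $G_i$ attached along $k$ of them.

\begin{corollary}\label{iwip}
Let $\phi$ be fully irreducible.
\begin{enumerate}
\item The centralizer of $\phi$ has a finite index subgroup $\langle\phi\rangle\times C$ such that some Grushko splitting is $C$-fixed.
\item An automorphism $\hat\phi$ representing $\phi$ preserves at most one elementary subgroup. In particular its fixed subgroup is not large.
\end{enumerate}
\end{corollary}

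\begin{proof}
The centralizer permutes the finitely many orbits in Theorem~\ref{quoted}(4), and no power of $\phi$ fixes a splitting. This gives (1).

The automorphism $\hat\phi$ acts on the completion of the tree in Theorem~\ref{quoted}(3) as a homothety with a unique fixed point $z$. A peripheral subgroup preserved by $\hat\phi$ has a unique fixed point, which must be $z$. If $\hat\phi$ preserves the stabilizer of the axis of $g$, then $\hat\phi(g)=g^{\pm1}$. So $g$ has translation length zero, and again its fixed point is $z$. Two distinct elementary subgroups cannot both arise in this way, since the stabilizer of $z$ is peripheral or cyclic.
\end{proof}

\section{Reductions}\label{s:end}

From now on we assume the hypotheses of Theorem~\ref{main}, and $O$ and $O'$ are the groups that witness the fullness of $\Gamma$ and $\Gamma'$. Primes refer to $G'$.

\subsection{Bivalent splittings}

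Choose a basis. Let $A$ be either a nonperipheral member $\langle x\rangle$ or the product $P_1*P_2$ of two peripheral members. Let $B$ be the product of the other members. The associated {\em bivalent splitting} $S$ has a vertex $u$ with group $B$, called the {\em center}, and either a loop for $x$ or two leaves with groups $P_1$ and $P_2$. We equip it with the edges $e_1,e_2$ that lead from $u$ to $x^{\pm1}u$, or to the vertices fixed by $P_1$ and $P_2$. Any other choice of orbit representatives at $u$ comes from another basis.

Two bivalent splittings are {\em disjoint} if they come from the same basis and their groups $A$ involve no common member. Any four members of a basis give rise to a disjoint pair. We use $(*)$ through two consequences. The centers of a disjoint pair have large intersection, and each center is the free product of two large subgroups generated by members of the basis.

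We recall the stabilizer of $S$ from \cite{Le}. Put $L=\Aut(P_1)\times\Aut(P_2)$ in the case of two leaves, and $L=1$ in the case of a loop. An element that fixes $S$ and acts trivially on $S/G$ is given by an element of $L$ and a pair $(\alpha_1,\alpha_2)$ of automorphisms of $B$ in the same outer class. Here $\alpha_i$ is the restriction of the lift at $e_i$. This is a direct product decomposition, and $\alpha*\id_A$ corresponds to $(\alpha,\alpha)$.

Let $H=H(S)$ be the group of pairs that lie in $O$. Its image in $\Out(B)$ contains $\Out^t(B)$. It has the normal subgroups
$$K_1=D_{e_1}(B)=\Inn(B)\times1,\qquad K_2=D_{e_2}(B)=1\times\Inn(B).$$
The next lemma provides our commensurability invariant.

\begin{lemma}\label{centralizer}
If $W\le B$ contains a nontrivial subnormal subgroup of $B$, then the centralizer of $D_{e_2}(W)$ in $\Out(G,\F)$ is $K_1\times L$. The same holds with $1$ and $2$ exchanged.
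\end{lemma}

\begin{proof}
Clearly $K_1\times L$ centralizes $K_2$. Let $\gamma$ centralize $D_{e_2}(W)$. By Lemma~\ref{twists}, $\gamma$ fixes the one-edge splitting given by $e_2$ and acts trivially on its quotient. In the case of a loop this splitting is $S$.

In the case of two leaves, $\gamma=\alpha*\beta$ with $\alpha\in\Aut(B*P_1)$ and $\beta\in\Aut(P_2)$, and $\alpha$ fixes $W$ pointwise. So $\alpha$ is the identity on $B$. It preserves the conjugacy class of $P_1$, so it fixes the splitting $B*P_1$ and the vertex with group $B$. Thus $\gamma$ fixes $S$.

In both cases $\alpha_2$ fixes $W$ pointwise. Hence $\alpha_2=\id$ and $\alpha_1$ is inner.
\end{proof}

\begin{lemma}\label{unique}
Let $S_1$ and $S_2$ be disjoint. An element of $\Out(G,\F)$ that centralizes a verbal subgroup of each $K_i(S_j)$ is trivial.
\end{lemma}

\begin{proof}
By Lemma~\ref{centralizer} it lies in $L(S_1)\cap L(S_2)$. So for each $j$ it has a representative that is the identity on the center of $S_j$. The two representatives agree on a large subgroup and hence are equal. The two centers generate $G$.
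\end{proof}

\subsection{Reduction to the action on twists}

The following argument goes back to Ivanov, and plays the same role in \cite{FH}.

\begin{lemma}[Twists suffice]\label{suffice}
If some normalization of $\Phi$ almost fixes $H(S)$ for every bivalent $S$, then Theorem~\ref{main} holds for $\Phi$.
\end{lemma}

\begin{proof}
Replace $\Phi$ by this normalization, and let $\gamma\in\Gamma$. Conjugation by $\gamma$ takes $K_i(S)$ to one of the twist groups of $\gamma S$. So for $y$ in a suitable verbal subgroup of $K_i(S)$,
$$\Phi(\gamma)\,y\,\Phi(\gamma)^{-1}=\Phi(\gamma y\gamma^{-1})=\gamma y\gamma^{-1}.$$
By Lemma~\ref{unique}, $\gamma^{-1}\Phi(\gamma)=1$. The same lemma gives the uniqueness of $h$.
\end{proof}

The hypothesis of this lemma is unaffected by passing to finite index subgroups. In \S\S\ref{s:action}--\ref{s:bases} we therefore assume that $\Gamma\le O$ and $\Gamma'\le O'$.

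\subsection{Proofs of the corollaries}

For Corollary~\ref{cor:comm}, let the $G_i$ be the factors of a Grushko decomposition that are not infinite cyclic. Then $(*)$ holds and $\Out(G)=\Out(G,\F)$. Taking $Q_i=\Out(G_i)$ shows that every finite index subgroup is full. The existence and uniqueness statements of Theorem~\ref{main} give (1) and (2), and the existence statement gives (3).

For Corollary~\ref{cor:mccool}, take $G_i=\langle x_i\rangle$ and $N=0$. Then $\Out^t(G,\F)=\PSO_n$ and $\Out(G,\F)=\SO_n$, and the quotient is the signed permutation group. Apply Theorem~\ref{main}. \qed

\section{Groups that fix a splitting}\label{s:fix}

In this section $(G,\F)$ is any finitely generated free product of rank at least two that has infinitely many ends.

\subsection{A canonical tree}

The construction below is a tree of cylinders in the sense of Guirardel--Levitt \cite{GL2}. For subgroups of $\Out(F_n)$ it is due to Guirardel--Horbez \cite{GH2}. We include proofs for free products.

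\begin{lemma}\label{elliptic}
If $T$ and $T'$ are $Y$-fixed, then the lift of $Y$ at an edge $e$ of $T$ is elliptic in $T'$.
\end{lemma}

\begin{proof}
Pull back a half-tree of a splitting to $G$ by an orbit map. Only finitely many edges of a Cayley graph leave the resulting set. So the half-tree determines a nonempty open and closed set of ends of $G$, equivariantly under $E$. These finite sets of edges have uniformly bounded diameter. Hence a locally constant function on the ends is constant on all sufficiently distant half-trees along any ray.

Let $\chi$ be the characteristic function of the set of ends on one side of $e$. It is nonconstant and $E_e$-invariant. Suppose that $E_e$ is not elliptic in $T'$.

If $y\in E_e$ is hyperbolic, then $\chi$ is constant on a half-tree containing the attracting end of its axis. Applying powers of $y^{-1}$ shows that $\chi$ is constant off a single end of $G$. This is impossible, as $G$ has no isolated ends.

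Otherwise $E_e$ fixes an end of $T'$ and all its elements are elliptic. Choose an edge pointing to this end beyond which $\chi$ is constant. Some $y\in E_e$ moves this edge, and so maps the half-tree behind it into the half-tree beyond it. Then $\chi$ is constant, a contradiction.
\end{proof}

\begin{lemma}\label{dominate}
Let $R\le\Out(G,\F)$, and let $T$ be maximal under refinement among the splittings that $R$ almost fixes. Then the vertex groups of $T$ are elliptic in every splitting $T'$ that $R$ almost fixes. In particular they are permuted by the normalizer of $R$.
\end{lemma}

\begin{proof}
Choose a verbal subgroup $Y$ for which $T$ and $T'$ are $Y$-fixed. If $G_v$ is not elliptic in $T'$, its minimal subtree is $E_v$-invariant. By Lemma~\ref{elliptic}, the lift at each edge of $T$ at $v$ fixes a point of this subtree. We may therefore replace $v$ by the subtree, $E$-equivariantly. This contradicts maximality.
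\end{proof}

Let $T$ be $Y$-fixed. Call a vertex $v$ {\em special} if $G_v\ne1$. The {\em cylinder} of an edge lift $\lambda$ is the subtree fixed by $\lambda$. Each edge lies in exactly one cylinder, and distinct cylinders meet only in special vertices. Form a bipartite tree $U$ whose vertices are the edge lifts and the special vertices, joining $\lambda$ to $v$ when $\lambda$ fixes $v$. The stabilizer of $\lambda$ in $E$ is $V\times\lambda$, where $V\le G$ is the fixed subgroup of $\lambda$. The group $V$ acts on the cylinder with finitely many orbits of edges.

\begin{lemma}\label{canonical}
The tree $U$ depends only on $Y$ and the vertex groups of $T$.
\end{lemma}

\begin{proof}
Let $T'$ be $Y$-fixed with the same vertex groups. Each $E_v$ is elliptic in $T'$, by Lemma~\ref{elliptic} if $v$ is not special. So there is an $E$-equivariant map $T\to T'$, which is onto by minimality. Thus every edge of $T'$ is fixed by an edge lift of $T$, and vice versa. So the edge lifts are the same. Finally, $\lambda$ fixes a special vertex $v$ exactly when it preserves $G_v$.
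\end{proof}

\subsection{Commuting subgroups}

\begin{proposition}\label{commuting}
Let $X_1$ and $X_2$ be commuting finitely generated groups.
\begin{enumerate}
\item If they lie in $\Out(G,\F)$, then one of them almost fixes a splitting.
\item If they lie in $\Aut(G,\F)$, then one of them almost fixes a splitting together with a vertex of it.
\end{enumerate}
\end{proposition}

\begin{proof}
We pass freely to finite index subgroups of the $X_i$. Enlarge $\F$ to a maximal proper free factor system that is virtually preserved by $X_1X_2$.

If this system is sporadic, then $X_1X_2$ fixes a one-edge splitting, which gives (1). In case (2), either $X_2$ is elliptic in this splitting, or it contains a hyperbolic element, whose axis is fixed pointwise by $[X_1,X_1]$.

Otherwise $X_1X_2$ contains a fully irreducible element, by Theorem~\ref{quoted}(2). Stable translation length is subadditive on commuting isometries. So by Theorem~\ref{quoted}(1) we may assume that some $\phi\in X_1$ is fully irreducible. By Corollary~\ref{iwip}(1), there are a homomorphism $j:X_2\to\Z$ and a Grushko splitting $T$ that is fixed, with trivial action on $T/G$, by
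$$X=\{\phi^{-j(x)}x: x\in X_2\}.$$
This group is finitely generated, commutes with $\phi$, and has the same commutator subgroup as $X_2$. This gives (1).

In case (2), form $U$ from $T$ and the outer image of $X$. Both $X$ and $\phi$ act on $U$, by Lemma~\ref{canonical}. If some $x\in X$ were hyperbolic on $U$, then some $\phi^ax^b$ with $a\ne0$ would fix its axis pointwise. This automorphism is fully irreducible and would preserve infinitely many peripheral subgroups, contrary to Corollary~\ref{iwip}(2). So $X$ is elliptic in $U$.

If $X$ fixes a special vertex we are done. If not, it fixes a unique vertex $\lambda$, and $\phi$ fixes $\lambda$ too. Then $X\le V\times\lambda$ acts on the cylinder through its projection $W\le V$, and $\phi$ fixes $W$ pointwise. By Corollary~\ref{iwip}(2), $W$ is not large. So $W$ almost fixes a vertex of the cylinder.
\end{proof}

\section{The action on bivalent splittings}\label{s:action}

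Fix a bivalent splitting $S$ of $G$, with groups $B,H,K_1,K_2,L$ as above. For $X\le\Out(G,\F)$ write $X^\Phi=\Phi(X\cap\Gamma)$. Our goal is the following.

\begin{proposition}\label{match}
There is a bivalent splitting $S'$ of $G'$ such that $\Phi$ maps a verbal subgroup of $H$ into $H'$, and maps a verbal subgroup of $K_i$ into $K_i'$ for $i=1,2$. Moreover
$$(H\times L)^\Phi=(H'\times L')\cap\Gamma',\qquad (K_i\times L)^\Phi=(K'_i\times L')\cap\Gamma'.$$
\end{proposition}

\subsection{Two properties of $H$}

\begin{lemma}\label{only}
Every splitting $T$ that $H$ almost fixes is $S$ or a collapse of $S$.
\end{lemma}

\begin{proof}
Let $R$ be a verbal subgroup of $H$ for which $T$ is $R$-fixed. Some element of $R$ is fully irreducible on $B$, and so fixes no splitting of $B$. Hence $B$ is elliptic in $T$. Sending each vertex of $S$ to the fixed point of its group defines a map $S\to T$ that is equivariant under the preimage of $R$ in $\Aut(G)$.

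If the images of two distinct edges overlap, then the lifts of $R$ at these edges coincide. Now $R$ contains $D_{e_1}(W)\times D_{e_2}(W)$ for some large $W$, so distinct edges at a central vertex have distinct lifts. The two edges are therefore $e$ and $ge$, where $g\ne1$ fixes the peripheral endpoint of $e$. An overlap would make $g$ fix an edge of $T$. So there are no overlaps, and the map is a collapse.
\end{proof}

\begin{lemma}\label{indecomposable}
If a direct product $\Delta_1\times\Delta_2\le\Out(G,\F)$ contains a verbal subgroup $R$ of $H$, then $[R,R]$ lies in $\Delta_1$ or in $\Delta_2$.
\end{lemma}

\begin{proof}
Let $\pi_1,\pi_2$ be the projections and put $R_i=R\cap K_i$. Since $R_1$ is nonabelian, we may assume that $\pi_1(R_1)$ is nonabelian. It commutes with $R_2$, so it lies in $K_1\times L$ by Lemma~\ref{centralizer}. Thus $[\pi_1(R_1),R_1]$ is a nontrivial subgroup of $\Delta_1\cap R_1$. Lemma~\ref{centralizer} now gives $\Delta_2\le K_2\times L$.

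Suppose that $\Delta_2\not\le L$. Then $[\Delta_2,R_2]$ is a nontrivial subgroup of $\Delta_2\cap R_2$, so $\Delta_1\le K_1\times L$. This is impossible, because $R$ has nontrivial image in $\Out(B)$. Hence $\Delta_2\le L$. So $\pi_2(R)$ commutes with $R$, and is abelian.
\end{proof}

\subsection{Splittings fixed by the image of a twist group}

\begin{proposition}\label{key}
Suppose that $H^\Phi$ almost fixes at most one one-edge splitting of $G'$, and that this splitting $T_0$, if it exists, is a leaf splitting. Then neither $K_1^\Phi$ nor $K_2^\Phi$ almost fixes a splitting other than $T_0$.
\end{proposition}

\begin{proof}
Suppose that $K_2^\Phi$ does. We derive a contradiction in five steps.

\medskip\noindent{\bf Step 1 (A single orbit of cylinders): }Let $T\ne T_0$ be maximal among the splittings that $K_2^\Phi$ almost fixes. Choose a verbal subgroup of $K_2$ that lies in $\Gamma$ and whose image $Y$ is such that $T$ is $Y$-fixed. The group $(H\times L)^\Phi$ normalizes $Y$. By Lemmas~\ref{dominate} and \ref{canonical} it preserves $U$. Let $N$ be its finite index subgroup acting trivially on $U/G'$.

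Choose a cylinder containing an edge whose one-edge collapse is not $T_0$, and collapse all cylinders outside its orbit. The new vertex groups can be read off from $U$, so $N$ permutes them. Rename the new splitting $T$ and its canonical tree $U$. Then $T\ne T_0$, there is one orbit of cylinders, and $N$ preserves $U$ and acts trivially on $U/G'$.

Fix an edge lift $\lambda$, with fixed subgroup $V$. For each neighbor $v$ of $\lambda$ in $U$ put $C_v=V\cap G'_v$. Call $v$ {\em marked} if $C_v=1$. The cylinder is a $V$-tree with trivial edge stabilizers. It contains the neighbors $v$ as distinct vertices, it is spanned by them, and its other vertices have trivial stabilizer. Conversely, inserting any such $V$-tree into $U$ in place of $\lambda$ gives a $Y$-fixed splitting. Let $\D$ be the set of these splittings. The group $N$ acts on $\D$.

\medskip\noindent{\bf Step 2 (Two cases): }A one-edge member of $\D$ would be determined by its vertex groups, hence fixed by $N$, hence equal to $T_0$. This would force $T=T_0$. So every member of $\D$ has at least two edges, and therefore
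\begin{equation}\label{none}
\text{$H^\Phi$ almost fixes no member of $\D$.}
\end{equation}

If $v$ is marked, then the edge of $U$ from $\lambda$ to $v$ defines an $N$-invariant one-edge splitting, which must be $T_0$. It is also given by the edge at $v$ in any member of $\D$ whose cylinder has $v$ as a leaf. Two orbits of marked vertices would give two such splittings. This leaves two cases.
\begin{itemize}
\item[(a)] There is no marked vertex. Then $V$ is a free product with peripheral subgroups $C_v$, and $\D$ is its set of Grushko splittings. As none of these has just one edge, $V$ has rank at least three.
\item[(b)] There is one $V$-orbit of marked vertices. Then $V$ is not elliptic in $T$, as otherwise $\D$ would have a one-edge member. The set $\D$ consists of the Grushko splittings of $V$ with a base point that has trivial stabilizer, possibly at the end of an extra edge.
\end{itemize}
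In both cases $\D$ is connected under refinement, because the outer space of a free product is connected \cite{GL1}.

For an unmarked neighbor $v$, a {\em star at $v$} is a member of $\D$ whose cylinder, modulo $V$, consists of $v$ with leaves and loops attached. At least two half-edges of this quotient issue from $v$.

\medskip\noindent{\bf Step 3 (The group $M$ and the map $\rho$): }Choose representatives $v_1,\dots,v_r$ for the $V$-orbits of neighbors of $\lambda$. Suppose that $\alpha\in\Aut(V)$ and $g_j\in V$ are such that $\alpha$ agrees with $i_{g_j}$ on $C_{v_j}$. These data define an automorphism of the graph of groups $U/G'$ that is $\alpha$ on $V$ and a conjugation on each other vertex group. Let $M\le\Out^t(G')$ be the group of outer classes so obtained. The construction also applies to $\alpha\times\id$ on $V\times\lambda$, so $M$ centralizes $Y$. It is normalized by $N$.

Two members of $\D$ lie in the same $M$-orbit if the quotients of their cylinders are isomorphic as graphs with labeled vertices $v_j$. So $M$ has finitely many orbits on $\D$. For $T_1\in\D$, the stabilizer $M_{T_1}$ has a finite index subgroup generated by the commuting twist groups
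$$Z_e=D_e(C_v),$$
where $e$ runs over the $V$-orbits of oriented edges of the cylinder that issue from a special vertex $v$ (see \cite{Le}).

Define $\rho:N\to\Aut(B)$ by applying $\Phi^{-1}$ and taking the coordinate $\alpha_1$. Its image contains a finite index subgroup of $\Aut^t(B)$. By Lemma~\ref{centralizer}, $M\cap\Gamma'\le(K_1\times L)^\Phi$. So $M_0=M\cap N$ has finite index in $M$, and
\begin{equation}\label{kernel}
\rho(M_0)\le\Inn(B)=B,\qquad M_0\cap\ker\rho\ \text{ commutes with }H^\Phi.
\end{equation}

\medskip\noindent{\bf Step 4 (Twists survive under $\rho$): }We claim that
\begin{itemize}
\item[(i)] $\rho(M_0)\ne1$;
\item[(ii)] if $C_v$ is infinite and $e$ issues from $v$ in the cylinder of a star at $v$, then $\rho(Z_e\cap M_0)$ is infinite.
\end{itemize}

In case (a), $M$ maps onto $\Out^t(V)$, so some element of $M_0$ is fully irreducible on $V$. If $\rho(M_0)=1$, then $H^\Phi$ commutes with it. By Corollary~\ref{iwip}(1), $H^\Phi$ then almost fixes a Grushko splitting of $V$, contrary to \eqref{none}. This proves (i).

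For (ii), collapse all edges of the star outside the orbit of $e$, and let $V_e\le V$ be the stabilizer of the image of $v$. It is the free product of $C_v$ and a nontrivial group, and it is large. We have $Z_e\le D_e(V_e)\le M$. Suppose that $\rho$ is not injective on $D_e(V_e)\cap M_0$. The kernel is a twist group with a large group of twistors. By \eqref{kernel} and Lemma~\ref{twists}, $H^\Phi$ fixes the one-edge splitting given by $e$. That splitting is then $T_0$, so $N$ fixes it. This is impossible, since an element that is fully irreducible on $V$ fixes no splitting of $V$. So $\rho$ is injective on $Z_e\cap M_0$, which proves (ii).

In case (b), let $X\cong V$ be the group of twists by elements of $V$ about the edge leading to a marked vertex. Then $X\le M$. The group $N$ normalizes $X$, and acts on it as the lifts at this edge act on $V$. Put $X_0=X\cap M_0$.

Suppose that $\rho(X_0)=1$. By \eqref{kernel}, $H^\Phi\cap N$ fixes a finite index subgroup of $V$ pointwise. As $V$ is large or virtually cyclic, a verbal subgroup acts trivially on $V$. It then fixes every neighbor of $\lambda$, and so fixes $T$, contrary to \eqref{none}. This proves (i).

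Now $\rho(X_0)$ is normalized by a finite index subgroup of $B$, so it is large. Hence $V$ is large, and $[X_0,K_1^\Phi\cap N]$ is a nontrivial normal subgroup of $X_0$ that lies in $H^\Phi$. By \eqref{kernel}, $M_0\cap\ker\rho$ centralizes this subgroup, and so acts trivially on $V$. But $Z_e$ acts faithfully on $V$, by conjugations, partial conjugations or transvections. This proves (ii).

\medskip\noindent{\bf Step 5 (An invariant elementary subgroup): }We first note that $\rho(M_0\cap M_{T_1})$ is not large for any $T_1\in\D$. Indeed, let $Z_e$ be one of the twist groups of $T_1$, at a vertex $v$ with $C_v$ infinite. Refine $T_1$ so that the other orbits of special vertices become leaves of the cylinder, and then collapse to a star at $v$. The group $Z_e$ lies in the product of the twist groups at $v$ in this star. There are at least two of these, and by (ii) they have nontrivial commuting images. So $\rho(Z_e\cap M_0)$ is not large. Commuting subgroups that are not large generate a subgroup that is not large, and the assertion follows.

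Let $J(T_1)$ be the stabilizer of $T_1$ in $N$. Since $M_0$ has finitely many orbits on $\D$, the product $M_0J(T_1)$ has finite index in $N$. By \eqref{kernel}, the outer image of $\rho(J(T_1))$ contains a finite index subgroup of $\Out^t(B)$. Say that $T_1$ {\em selects} an elementary subgroup of $B$ if a finite index subgroup of $\rho(J(T_1))$ preserves it. By Corollary~\ref{iwip}(2), $T_1$ selects at most one. If $\rho(M_0\cap M_{T_1})$ is infinite, then $T_1$ selects the elementary subgroup containing it.

Some member of $\D$ selects a subgroup. If some $C_v$ is infinite, this follows from (ii). Suppose that all $C_v$ are finite. Then $M_T$ is finite and $\D$ is locally finite, so the groups $J(T_1)$ are all commensurable. By (i) and normality, there is $m\in M_0$ with $\rho(m)$ nonperipheral. For $j\in J(T)\cap J(mT)$, the commutator $j^{-1}m^{-1}jm$ lies in the finite group $M_T$. So a finite index subgroup of $J(T)$ commutes with $m$, and $T$ selects the stabilizer of the axis of $\rho(m)$.

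Now let $T_1$ refine $T_2$ in $\D$. A finite index subgroup of $J(T_1)$ fixes $T_2$, so $T_1$ selects whatever $T_2$ selects. Conversely, suppose that $T_1$ selects $\Lambda$. If $\rho(M_0\cap M_{T_2})$ is infinite, then $T_2$ selects a subgroup, which must be $\Lambda$. Suppose that it is finite. Since $M_0$ has finitely many orbits of such pairs of splittings, $M_0\cap M_{T_2}$ and $J(T_1)\cap J(T_2)$ generate a finite index subgroup of $J(T_2)$. So $\rho(J(T_1))$ and $\rho(J(T_2))$ are commensurable, and again $T_2$ selects $\Lambda$.

As $\D$ is connected, all its members select the same $\Lambda$. So $\rho(N)$ preserves $\Lambda$. But $\rho(N)$ contains a finite index subgroup of $\Inn(B)$, which normalizes no elementary subgroup. This is the desired contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{match}}

We claim that $H^\Phi$ almost fixes either a bivalent splitting or a one-edge splitting $P*P'$ with both factors nonperipheral. Suppose not. Then every one-edge splitting that it almost fixes is a leaf splitting. Two compatible leaf splittings form a bivalent splitting, so a maximal almost fixed splitting has at most one edge. By Lemma~\ref{dominate}, the hypothesis of Proposition~\ref{key} holds.

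If $T_0$ does not exist, apply Proposition~\ref{commuting}(1) to the finitely generated groups $K_1^\Phi$ and $K_2^\Phi$. If $T_0$ is the leaf splitting $P*P'$ with $P'$ peripheral, then $H^\Phi$ fixes it, by uniqueness. So $H^\Phi\le\Aut(P)\times\Aut(P')$, and we apply Proposition~\ref{commuting}(2) to the images of the $K_i^\Phi$ in $\Aut(P)$. Attaching the leaf at the resulting vertex gives a proper refinement of $T_0$ that some $K_i^\Phi$ almost fixes. Either way Proposition~\ref{key} is contradicted. This proves the claim.

Thus a verbal subgroup of $H$ maps into a direct product $H(S')\times L(S')$ or $\Aut(P)\times\Aut(P')$. After shrinking it, we may assume that both of its projections lie in $\Gamma'$. By Lemma~\ref{indecomposable}, a smaller verbal subgroup $R$ maps into one factor. If that factor is not $H(S')$, then there is a one-edge splitting $G'=P*P'$, with $P'$ nonperipheral, such that $\Phi(R)\le\Aut(P)\times1$. In that case we form a new bivalent splitting $S'$ from members of a basis of $P'$. In all cases $\Phi(R)\le H'=H(S')$.

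By symmetry, $\Phi^{-1}$ maps a verbal subgroup of $H'$ into $H(S'')$ for some bivalent $S''$. Then $H$ almost fixes $S''$, so $S''=S$ by Lemma~\ref{only}. Hence $\Phi(R)$ contains a verbal subgroup of $H'$. By Lemma~\ref{only} again, the normalizer of $\Phi(R)$ fixes $S'$. So $\Phi$ maps the stabilizer of $S$ in $\Gamma$ into the stabilizer of $S'$ in $\Gamma'$, and by symmetry onto it.

The groups $\Phi(R\cap K_1)$ and $\Phi(R\cap K_2)$ are nontrivial commuting subgroups of $H'$, normalized by a finite index subgroup of $H'$. No nontrivial element of $H'$ centralizes a finite index subgroup of $K_1'\times K_2'$. Taking commutators, we see that $\Phi(R\cap K_1)$ meets one of the $K_i'$ nontrivially, and we number the edges so that it is $K_1'$. Lemma~\ref{centralizer} gives $\Phi(R\cap K_2)\le K_2'$, and then $\Phi(R\cap K_1)\le K_1'$. Taking centralizers gives the second displayed equality. The first follows, since $(H\times L)\cap\Gamma$ is the subgroup of the stabilizer of $S$ that normalizes $R\cap K_1$. \qed

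\section{Recovering a free factor}\label{s:factor}

\subsection{Commensurations that centralize $\Out^t(B)$}

Since $B$ is large, $\Aut(B)$ embeds in $\Comm(B)$.

\begin{lemma}\label{inner}
Let $B$ be the center of a bivalent splitting, and let $\theta\in\Comm(B)$. Suppose that $\theta\alpha\theta^{-1}\in\Inn(B)\alpha$ for all $\alpha$ in a finite index subgroup of $\Aut^t(B)$. Then $\theta\in\Inn(B)$.
\end{lemma}

\begin{proof}
The conjugate by $\theta$ of the given subgroup has the same outer image, and contains a finite index subgroup of $\Inn(B)$. So it has finite index in $\Aut^t(B)$, and $\theta^{-1}$ also satisfies the hypothesis.

Choose a one-edge splitting $T$ of the form $B=P_1*P_2$ with both $P_i$ large. For $w\in P_1$ and a vertex $v$ of $T$, let $\nu_v(w)$ be the representative of the twist $i_w*\id$ that is the identity on $B_v$. Throughout, $w$ ranges over a sufficiently small finite index subgroup of $P_1$.

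The automorphisms $\theta\nu_v(w)\theta^{-1}$ represent the same twists, and they fix pointwise the $\theta$-image of a finite index subgroup of $B_v$. By Lemma~\ref{twists}(1), this image is elliptic. The same holds for $\theta^{-1}$. So $\theta$ permutes the commensurability classes of vertex groups, and hence the vertices of $T$. Moreover
$$\theta\nu_v(w)\theta^{-1}=\nu_{\theta v}(w),$$
because both sides represent the same outer class and they agree on a large subgroup.

If $B_v$ is conjugate to $P_1$, the common fixed set of the $\nu_v(w)$ in $T$ is $\{v\}$. If $B_v$ is conjugate to $P_2$, it is the union of the edges at $v$. So $\theta$ preserves the types of vertices and preserves adjacency. After composing with an inner automorphism, we may assume that $\theta$ fixes the edge $[u,v]$ with $B_u=P_1$ and $B_v=P_2$.

Then $\theta$ commutes with $\nu_v(w)\nu_u(w)^{-1}=i_w$. So $\theta$ is the identity on a finite index subgroup of $P_1$. For each $p\in P_1$ it therefore commutes with $\nu_{pv}(w)=i_{pwp^{-1}}\nu_u(w)$, and so fixes $pv$. Thus $\theta$ fixes all edges at $u$. The roles of $P_1$ and $P_2$ are symmetric, and the argument applies to any fixed edge. So $\theta$ acts trivially on $T$. For $g$ in the domain of $\theta$, the elements $g$ and $\theta(g)$ now act alike on $T$, so they are equal.
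\end{proof}

\subsection{The form of $\Phi$ on $H$}

\begin{proposition}\label{local}
In Proposition~\ref{match}, one can choose the edges $e_1',e_2'$ of $S'$ and an isomorphism $f:B\to B'$ matching the peripheral subgroups so that
$$\Phi(\alpha_1,\alpha_2)=(f\alpha_1f^{-1},\,f\alpha_2f^{-1})$$
on a verbal subgroup of $H$.
\end{proposition}

\begin{proof}
The coordinate $\alpha_1$ defines a homomorphism $(H\times L)\cap\Gamma\to\Aut(B)$ with kernel $(K_2\times L)\cap\Gamma$. Its image $\mathcal A$ contains a finite index subgroup of $\Aut^t(B)$. By Proposition~\ref{match}, $\Phi$ induces an isomorphism $\mathcal A\to\mathcal A'$ that carries a finite index subgroup of $\Inn(B)$ onto one of $\Inn(B')$. This restriction is a commensuration $f_1$ from $B$ to $B'$, and the isomorphism is $\alpha\mapsto f_1\alpha f_1^{-1}$.

Choose a characteristic finite index subgroup $B_*\le B$ in the domain of $f_1$, and let $g\in B$. If $\alpha\in\mathcal A$ acts trivially on $B/B_*$, then
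$$i_g\alpha i_g^{-1}=i_{g\alpha(g)^{-1}}\,\alpha\qquad\text{with }g\alpha(g)^{-1}\in B_*.$$
So $f_1i_gf_1^{-1}\in\Comm(B')$ satisfies the hypothesis of Lemma~\ref{inner}, and is inner. The same applies to $f_1^{-1}$. Thus $f_1$ extends to an isomorphism $B\to B'$.

The coordinate $\alpha_2$ gives a second isomorphism $f_2$. Since $\alpha_1$ and $\alpha_2$ always lie in the same outer class, Lemma~\ref{inner} shows that $f_2^{-1}f_1$ is inner. Replacing $e_2'$ by a $B'$-translate, we arrange that $f_1=f_2=f$. The displayed formula then holds on any verbal subgroup that maps into $H'$.

It remains to treat the peripheral subgroups. Choose a Grushko splitting of $B$ each of whose edges belongs to a bivalent splitting of $B$. One can take leaves and loops attached to a central vertex; if $B$ has just one peripheral class, place it at that vertex. An edge $e$ of this splitting then belongs to a bivalent splitting of $G$ disjoint from $S$. Let $B_0$ be the intersection of the two centers.

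We have $D_e(B_0)\le H$. By Proposition~\ref{match} for the second splitting, $\Phi$ maps a verbal subgroup of $D_e(B_0)$ to twists, and so into $\Out^t(G')$. Let $P'$ be a peripheral subgroup of $B'$. Each element of this verbal subgroup, restricted to $B$, thus has a representative fixing $f^{-1}(P')$ pointwise. By Lemma~\ref{twists}(1), $f^{-1}(P')$ is elliptic in the one-edge splitting of $B$ given by $e$. This holds for each $e$, so $f^{-1}(P')$ lies in a peripheral subgroup. By symmetry, $f$ matches the peripheral subgroups.
\end{proof}

In particular $\Phi(D_{e_i}(w))=D_{e_i'}(f(w))$ for $w$ in a verbal subgroup of $B$. So $f$ is determined by $e_1'$. Translating $e_1'$ and $e_2'$ by $g\in G'$ replaces $f$ by $i_gf$.

\begin{corollary}\label{recognize}
Let $S^*$ be a bivalent splitting of $G'$ with center $B^*$ and edges $e_1^*,e_2^*$. Let $W\le B$ be large, and let $f_0:W\to B^*$ be an injection with large image. Suppose that $\Phi(D_{e_i}(w))=D_{e_i^*}(f_0(w))$ for $i=1,2$ and all $w$ in a verbal subgroup of $W$. Then in Proposition~\ref{local} we can take $S'=S^*$ and $e_i'=e_i^*$, and $f$ then extends $f_0$.
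\end{corollary}

\begin{proof}
By Lemma~\ref{twists}(2), $S'=S^*$ and $e_i'$ is in the orbit of $e_i^*$. Translate so that $e_1'=e_1^*$. Then $e_2^*=be_2'$ for some $b\in B'$, and $f=f_0=i_bf$ on a verbal subgroup of $W$. Hence $b=1$, and $f=f_0$ on $W$.
\end{proof}

\section{From one basis to all bases}\label{s:bases}

Say that a normalization {\em almost fixes a basis} if it almost fixes $H(S)$ for each bivalent splitting $S$ coming from that basis. By Lemma~\ref{suffice}, the following proposition completes the proof of Theorem~\ref{main}.

\begin{proposition}\label{all}
Some normalization of $\Phi$ almost fixes every basis.
\end{proposition}

\noindent{\bf Step 1 (One basis): }We first let the normalization depend on the basis.

\begin{lemma}\label{one}
Each basis is almost fixed by some normalization of $\Phi$.
\end{lemma}

\begin{proof}
Choose disjoint bivalent splittings $S_1,S_2$ from the basis. Write $G=B_0*A_1*A_2$, so that their centers are $B_1=B_0*A_2$ and $B_2=B_0*A_1$. Proposition~\ref{local} for $S_1$ gives a decomposition $G'=B_1'*A_1'$ and an isomorphism $f_1:B_1\to B_1'$. On a verbal subgroup, $\Phi$ sends $\alpha*\id$ to $f_1\alpha f_1^{-1}*\id$.

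The twists about the edges of $S_2$ by elements $w\in B_0$ have the form $\alpha*\id$. For $w$ in a verbal subgroup of $B_0$, their images are therefore the twists by $f_1(w)$ in the bivalent splitting given by $f_1(A_2)$, whose center is $B_2'=f_1(B_0)*A_1'$. By Corollary~\ref{recognize}, the isomorphism for $S_2$ is a map $f_2:B_2\to B_2'$ that agrees with $f_1$ on $B_0$. The two maps define an isomorphism
$$h:\ G=B_1*_{B_0}B_2\longrightarrow B_1'*_{f_1(B_0)}B_2'=G'$$
with $h(\F)=\F'$. Replace $\Phi$ by the corresponding normalization. Then $f_1$ and $f_2$ are identity maps, and $\Phi$ almost fixes $H(S_2)$.

The twists about the edges of $S_1$ by elements of $B_0$ lie in $H(S_2)$. By Corollary~\ref{recognize}, Proposition~\ref{local} holds for $S_1$ with $S_1'=S_1$, with the same edges, and with an isomorphism that is the identity on $B_0$. This isomorphism has the form $i_gf_1=i_g$, so $g=1$. Thus $\Phi$ almost fixes $H(S_1)$.

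Let $S_3$ be any other bivalent splitting from the basis, with center $B_3$. For $j=1,2$, the group $B_3\cap B_j$ is the product of all but at most four members of the basis, so it is large. The twists about the edges of $S_3$ by its elements lie in $H(S_j)$. By Corollary~\ref{recognize}, we have $S_3'=S_3$ with the same edges, and the isomorphism for $S_3$ is the identity on $B_3\cap B_1$ and on $B_3\cap B_2$. These groups generate $B_3$. So $\Phi$ almost fixes $H(S_3)$.
\end{proof}

\noindent{\bf Step 2 (All bases): }We now compare the normalizations for different bases.

\begin{proof}[Proof of Proposition~\ref{all}]
By \cite{FR}, any two bases are joined by a sequence of moves of two kinds. One conjugates a peripheral member by an element of another member. The other multiplies the generator of a nonperipheral member, on one side, by an element of another member.

Each move involves two members. It preserves the subgroup they generate, and it leaves the remaining members unchanged. At least four members remain, so the two bases share a disjoint pair $S_1,S_2$ of bivalent splittings. The normalizations that Lemma~\ref{one} provides for the two bases both almost fix $H(S_1)$ and $H(S_2)$. They differ by conjugation by an element of $\Out(G,\F)$, and this element is trivial by Lemma~\ref{unique}. So one normalization serves for every basis.
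\end{proof}

\end{document}
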